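\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\VC}{\mathcal{VC}}
\newcommand{\VCC}{\mathcal{VC}_{\mathrm{Cartan}}}

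\begin{document}

\begin{center}
{\boldmath\LARGE\bf Vanishing $2$-cohomology without treeability}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
A countable group belongs to Popa's class $\VC$ if the $2$-cocycle of each of its free cocycle actions on a II$_1$ factor is a coboundary. Popa, Shlyakhtenko and Vaes suggested that $\VC$, its analogue $\VCC$ for Cartan inclusions, and the class of treeable groups might all coincide. We prove that no two of them do. We construct a finitely generated group in $\VC$ that is nonamenable and has fixed price $1$, and thus is not treeable. We also prove that $\VC$ contains every countable locally free group, and that one of these groups is treeable without belonging to $\VCC$. The first result rests on a flexibility theorem for $1$-cocycles of free groups on arbitrary II$_1$ factors: such a cocycle can be almost trivial on the generators and still approximate any prescribed unitaries on a list of words fixed in advance.
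\end{abstract}

\section{Introduction}

Ocneanu proved in \cite{O85} that every free cocycle action of a countable amenable group on the hyperfinite II$_1$ factor can be perturbed to a genuine action. This is a splitting theorem. If $B\subset M$ is an irreducible regular inclusion of II$_1$ factors, then $M$ is the crossed product of $B$ by a free cocycle action $(\al,u)$ of $\Gamma=\cN_M(B)/\cU(B)$, and $u$ is a coboundary exactly when the quotient map $\cN_M(B)\to\Gamma$ has a homomorphic section.

In \cite{P18}, Popa posed the problem of identifying the class $\VC$ of countable groups for which such a section always exists, whatever the factor $B$. He showed that $\VC$ contains the amenable groups and is stable under free products amalgamated over a finite subgroup. He also showed that membership is very restrictive. The cocycles of Connes and Jones \cite{CJ84} force $L(\Gamma)$ to embed into $L(\F_2)$ for every $\Gamma\in\VC$, so that for instance $\Gamma$ has the Haagerup property and its infinite subgroups have amenable centralizers.

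Popa, Shlyakhtenko and Vaes \cite{PSV18} extended the vanishing theorem to amenable groupoids, and this was the main step in their classification of regular subalgebras of the hyperfinite II$_1$ factor. They also introduced a relative class $\VCC$. Here one considers the cocycle actions that preserve a Cartan subalgebra $A\subset B$, have their $2$-cocycle in $\cN_B(A)$ and are outer on the associated equivalence relation, and one asks for a coboundary with values in $\cN_B(A)$.

Recall that a group is \emph{treeable} if it has a free probability measure preserving (pmp) action whose orbits are the connected components of an acyclic Borel graph. All the examples in \cite{P18} are treeable, and so is every member of $\VCC$ by \cite[Proposition 6.3]{PSV18}. It was suggested in \cite[Remarks 4.5]{P18} and in \cite[Section 6]{PSV18} that this is the complete answer:
$$\Gamma\in\VC\quad\overset{?}{\Longleftrightarrow}\quad\Gamma\in\VCC\quad\overset{?}{\Longleftrightarrow}\quad\Gamma\text{ is treeable.}$$
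We prove that no two of these three properties are equivalent. Our main result is the following. A group has \emph{fixed price $1$} if all its free pmp actions have cost $1$ in the sense of \cite{G99}.

\begin{letterthm}\label{thm.A}
There exists a finitely generated nonamenable group $\Gamma\in\VC$ that has fixed price $1$. In particular, $\Gamma$ is not treeable and $\Gamma\notin\VCC$.
\end{letterthm}

The same circle of ideas puts a classical family of groups into $\VC$. A group is \emph{locally free} if its finitely generated subgroups are free.

\begin{letterthm}\label{thm.B}
Every countable locally free group belongs to $\VC$. In particular, its von Neumann algebra embeds into $L(\F_2)$.
\end{letterthm}

For Cartan inclusions, treeability is necessary but turns out not to be sufficient.

\begin{letterthm}\label{thm.C}
The locally free group
$$G=\bigl\langle\, b,\,c,\,a_0,\,a_1,\,a_2,\ldots \bigm| a_n=a_{n+1}^2\,b\,a_{n+1}\,c\,a_{n+1}\ \text{ for all } n\geq 0\,\bigr\rangle$$
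is treeable, and is even orbit equivalent to $\F_3$. It belongs to $\VC$, but not to $\VCC$.
\end{letterthm}

So $\VCC$ is not invariant under orbit equivalence. We do not decide whether every treeable group, or every group in $\VCC$, belongs to $\VC$.

The proof of Theorem \ref{thm.A} combines two facts about $1$-cocycles. The first is \cite[Theorem C]{PSV18}, by which the $1$-cocycles for a free action of an amenable group are approximate coboundaries. We use it for the infinite dihedral group. The second concerns free groups and is of independent interest. What matters is that the words depend neither on the factor, nor on the action, nor on the targets.

\begin{letterthm}\label{thm.D}
Let $m\geq1$ and $\eps>0$. There exist $w_1,\ldots,w_m\in\F_4$ with the following property. For every free action $\al$ of $\F_4$ on a II$_1$ factor $B$ and all $z_1,\ldots,z_m\in\cU(B)$, there is a $1$-cocycle $x:\F_4\to\cU(B)$ for $\al$ such that
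$$\|x_s-1\|_2<\eps\ \text{ for each of the four generators } s,\qquad \|x_{w_i}-z_i\|_2<\eps\ \text{ for } i=1,\ldots,m.$$
\end{letterthm}

Theorem \ref{thm.D} allows us to impose new relations on a tuple of unitaries while hardly moving it. We repeat this infinitely often, making successive generating sets commute with larger and larger finite groups. The cost then tends to $1$, while the unitaries converge. Limits of this shape are familiar from Dunwoody's inaccessible group \cite{D93}.

The closest earlier work to Theorem \ref{thm.D} is OpenAI's isomorphism of the free group factors \cite{OAI26a}. There, a trace preserving flow on $L(\F_{n+1})$, in the tradition of \cite{V02}, moves $n$ free generators very little and approximately multiplies a long word in them by the remaining free generator. Our Lemmas \ref{lem.flow} and \ref{lem.small} are versions of results from that paper, and we include short proofs. Related perturbations are used for the generator problem in \cite{OAI26b}. The new point in Theorem \ref{thm.D} is that no freeness is assumed. We produce the freeness by a small perturbation of one extra generator. Theorem \ref{thm.B} combines the same flow with Jaikin-Zapirain's theorem on compressed subgroups of free groups \cite{JZ24}.

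Theorem \ref{thm.C} is proved by ergodic theory. The idea of using a positive word to play Bernoulli actions against actions with a height function comes from OpenAI's group without fixed price \cite{OAI26c}, although we use no result of that paper. A height function gives a treeing of $G$. A measured version of Stallings folding \cite{St83} shows that in \emph{every} treeable action of $G$, the subgroup $\langle b,c\rangle$ is nowhere strongly ergodic. By a theorem of Chifan and Ioana \cite{CI08}, this cannot happen inside the orbit relation of a Bernoulli action.

\section{Cocycle actions, crossed products and lifts}\label{sec.prelim}

Apart from ultrapowers, all II$_1$ factors have separable predual. This does not affect the class $\VC$, by \cite[Proposition 1.5]{P18}. We fix a free ultrafilter $\om$ on $\mathbb N$.

Let $(\al,u)$ be a cocycle action of a countable group $\Gamma$ on a II$_1$ factor $B$. Assume that it is \emph{free}, i.e.\ that $\al_g$ is outer for $g\neq e$. The crossed product $M$ is generated by $B$ and unitaries $u_g$ with $\Ad u_g|_B=\al_g$ and $u_gu_h=u(g,h)u_{gh}$. We have $B'\cap M=\C1$. We say that the unitaries in $\cU(B)u_g$ have \emph{degree} $g$. Degrees multiply, and a unitary of degree $g\neq e$ has trace zero.

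A \emph{lift} of a subgroup $\Lambda<\Gamma$ is a homomorphism $\pi:\Lambda\to\cU(M)$ such that $\pi(g)$ has degree $g$ for all $g\in\Lambda$. Thus $u$ is a coboundary if and only if $\Gamma$ has a lift. A lift $\pi$ of $\Lambda$ defines a free action $\beta=\Ad\pi$ on $B$. The other lifts of $\Lambda$ are the maps $g\mapsto x_g\pi(g)$ where $x:\Lambda\to\cU(B)$ is a \emph{$1$-cocycle}, meaning that $x_{gh}=x_g\beta_g(x_h)$. We use the following known results.

\begin{theorem}\label{thm.known}
In the setting above, the following holds.
\begin{enumerate}
\item {\rm(\cite[Theorem 0.1]{P18})} Every amenable subgroup of $\Gamma$ has a lift.
\item {\rm(\cite[Theorem C]{PSV18})} Any two lifts of an amenable subgroup are conjugate by a unitary in $B^\om$.
\item {\rm(\cite{J80}, see \cite[Proposition 1.3]{P18})} Any two lifts of a finite subgroup are conjugate by a unitary in $B$.
\item {\rm(\cite{P92}, \cite[Theorem 0.1]{P13})} There is a Haar unitary in $B^\om$ that is free from $M$ inside $M^\om$.
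\end{enumerate}
\end{theorem}

We also need two standard facts about freeness. Let $Q$ be a von Neumann subalgebra of a tracial von Neumann algebra.
\begin{enumerate}
\item[(F1)] Let $v$ be a Haar unitary that is free from $Q$. Let $Q_0\subset Q$ be a von Neumann subalgebra and $\pi:\Lambda\to\cU(Q)$ a homomorphism with $\tau(y\pi(g))=0$ for all $y\in Q_0$ and $g\neq e$. Then $Q_0$ and the Haar unitaries $\pi(g)v\pi(g)^*$, $g\in\Lambda$, form a free family.
\item[(F2)] If $Q$ and Haar unitaries $(v_j)_j$ form a free family and $z_j\in\cU(Q)$, then the $z_jv_j$ are Haar unitaries that form a free family together with $Q$. The same holds for the $v_jz_j$.
\end{enumerate}

\begin{lemma}\label{lem.fixed}
Let $\pi$ be a lift of a finite subgroup $K<\Gamma$ and denote by $B^K$ the II$_1$ factor $B\cap\pi(K)'$. If $g\in\Gamma$ commutes with $K$, there is a unitary of degree $g$ that commutes with $\pi(K)$. If moreover $g\notin K$, every such unitary induces an outer automorphism of $B^K$.
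\end{lemma}

\begin{proof}
The first statement follows by applying Theorem \ref{thm.known}(3) to the lifts $\pi$ and $u_g\pi(\cdot)u_g^*$.

If the induced automorphism of $B^K$ is inner, we find a unitary $y$ of degree $g$ that commutes with $B^K$. Let $U$ and $U_k$ be the unitaries on $L^2(B)$ given by $\Ad y$ and $\Ad\pi(k)$. Since $U$ commutes with the right action of $B^K$, it belongs to the basic construction of $B^K\subset B$, which is $\bigoplus_{k\in K}BU_k\cong B\rtimes K$. Write $U=\sum_k b_kU_k$ and take $k$ with $b_k\neq0$. Then $yby^*\,b_k=b_k\,\pi(k)b\pi(k)^*$ for all $b\in B$. So $y^*b_k\pi(k)$ is a nonzero scalar, and $g=k$.
\end{proof}

The next lemma is an approximate version of the $KAK$ decomposition of a unitary group.

\begin{lemma}\label{lem.dihedral}
Let $\beta$ be a free action of $D=\langle k,l\mid k^2=l^2=e\rangle$ on a II$_1$ factor $N$, and let $N^k$ be the fixed point algebra of $\beta_k$. The products $x\,\beta_l(x')$ with $x,x'\in\cU(N^k)$ are $\|\cdot\|_2$-dense in $\cU(N)$.
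\end{lemma}

\begin{proof}
We work in $N\rtimes D$ and fix $z\in\cU(N)$. The amenable subgroup $\langle k,lkl\rangle$ is the free product of $\langle k\rangle$ and $\langle lkl\rangle$. So it has a lift given by $k\mapsto u_k$ and $lkl\mapsto zu_{lkl}z^*$. By Theorem \ref{thm.known}(2), there is an $x\in\cU(N^\om)$ with
$$xu_kx^*=u_k\qquad\text{and}\qquad xu_{lkl}x^*=zu_{lkl}z^*.$$
Then $x'=\beta_l(x^*z)$ commutes with $u_k$, and $z=x\beta_l(x')$. Averaging over $\{e,k\}$ shows that $x,x'\in(N^k)^\om$. It remains to represent $x$ and $x'$ by sequences in $\cU(N^k)$.
\end{proof}

\section{\boldmath Vanishing of $2$-cohomology for a group of fixed price $1$}\label{sec.main}

We now deduce Theorem \ref{thm.A} from Theorem \ref{thm.D}, which is proved in the next section.

Let $\Sigma=D\wr\Z$, a finitely generated solvable group. Denote by $k_n,l_n\in\Sigma$ the generators of the $n$-th copy of $D$. For $n\geq0$, put $K_n=\langle k_1,\ldots,k_n\rangle\cong(\Z/2\Z)^n$. Define $\Gamma_n$ by adjoining to $\Sigma$ two quadruples of generators $s_n=(s_{n,1},\ldots,s_{n,4})$ and $s_{n+1}=(s_{n+1,1},\ldots,s_{n+1,4})$, subject only to the relations
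$$[s_{n,i},K_n]=[s_{n+1,i},K_{n+1}]=\{e\}\qquad(i=1,\ldots,4).$$
Given words $w_{n,1},\ldots,w_{n,8}\in\F_4$, define $\phi_n:\Gamma_n\to\Gamma_{n+1}$ to be the identity on $\Sigma$ and on $s_{n+1}$, and put
\begin{equation}\label{eq.phi}
\phi_n(s_{n,i})=w_{n,i}(s_{n+1})\;l_{n+1}\;w_{n,i+4}(s_{n+1})\;s_{n+2,i}\qquad(i=1,\ldots,4).
\end{equation}
All four factors commute with $K_n$, so $\phi_n$ is a well defined homomorphism. It is surjective, because we can solve \eqref{eq.phi} for $s_{n+2,i}$.

We choose the words by induction. Suppose that $\psi_n=\phi_{n-1}\circ\cdots\circ\phi_0:\Gamma_0\to\Gamma_n$ has been defined, with $\psi_0=\mathrm{id}$. Take $L_n\geq1$ such that each of the eight elements $\psi_n(s_{0,i})$, $\psi_n(s_{1,i})$ is a product of elements of $\Sigma$ and at most $L_n$ letters $s_{n,j}^{\pm1}$, $s_{n+1,j}^{\pm1}$. Let $w_{n,1},\ldots,w_{n,8}$ be the words given by Theorem \ref{thm.D} for $m=8$ and
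$$\eps_n=2^{-n}/L_n.$$
Finally, let $\Gamma=\Gamma_0/\bigcup_n\ker\psi_n$ be the direct limit of the groups $\Gamma_n$. We keep the notation $s_{n,i}$ for the images in $\Gamma$.

\begin{proof}[Proof of Theorem \ref{thm.A}]
\emph{Algebraic properties.} The group $\Gamma$ is finitely generated, as a quotient of $\Gamma_0$. Since $\Sigma$ is a retract of each $\Gamma_n$, it embeds into each $\Gamma_n$ and hence into $\Gamma$. The quotient of $\Gamma_n$ by the normal closure of $\Sigma$ is the free group on $s_n,s_{n+1}$. By \eqref{eq.phi}, the $\phi_n$ induce isomorphisms between these quotients. We obtain a homomorphism $\Gamma\to\F_8$ that is trivial on $\Sigma$ and maps $(s_n,s_{n+1})$ to a basis, for every $n$. So $\Gamma$ is nonamenable, and
\begin{equation}\label{eq.outside}
w(s_n)\notin\Sigma\qquad\text{for all } n\geq0 \text{ and all } w\in\F_4\setminus\{e\}.
\end{equation}

\emph{Fixed price $1$.} Let $\Gamma\curvearrowright(X,\mu)$ be a free pmp action. The orbit relation of $\Sigma$ is hyperfinite by \cite{CFW81}, and thus has cost $1$. Let $X_n$ be a fundamental domain for $K_n$, so that $\mu(X_n)=2^{-n}$. The eight elements $s_{n,i},s_{n+1,i}$ commute with $K_n$ and generate $\Gamma$ together with $\Sigma$. So their restrictions to $X_n$, together with $\Sigma$, generate the orbit relation of $\Gamma$. Its cost is therefore at most $1+8\cdot2^{-n}$ for every $n$, and hence equals $1$. By \cite[Th\'eor\`eme 4]{G99}, a nonamenable group of cost $1$ is not treeable. By \cite[Proposition 6.3]{PSV18}, it follows that $\Gamma\notin\VCC$.

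\emph{Vanishing of $2$-cohomology.} Let $M$ be the crossed product of a II$_1$ factor $B$ by a free cocycle action of $\Gamma$. By Theorem \ref{thm.known}(1), we can fix a lift $\pi$ of $\Sigma$. Call a homomorphism $\pi_n:\Gamma_n\to\cU(M)$ \emph{admissible} if it extends $\pi$ and if the degree of each $\pi_n(g)$ is the image of $g$ in $\Gamma$. Lemma \ref{lem.fixed} provides an admissible $\pi_0$. We claim that for every admissible $\pi_n$, there is an admissible $\pi_{n+1}$ such that
\begin{equation}\label{eq.step}
\|\pi_{n+1}(\phi_n(s))-\pi_n(s)\|_2\leq3\eps_n\qquad\text{for all } s\in\{s_{n,i},s_{n+1,i}\mid i=1,\ldots,4\}.
\end{equation}

To prove the claim, write $w_j=w_{n,j}$ and $l=l_{n+1}$, and let $\si=\pi_n(s_{n+1})\in\cU(M)^4$. By Lemma \ref{lem.fixed}, choose unitaries $y_i$ of degree $s_{n+2,i}$ that commute with $\pi(K_{n+2})$. Define $z_1,\ldots,z_4$ by
$$\pi_n(s_{n,i})=w_i(\si)\;z_i\,\pi(l)\;w_{i+4}(\si)\;y_i.$$
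By \eqref{eq.phi}, $z_i$ has degree $e$. All other terms in the formula commute with $\pi(K_n)$. So $z_i\in\cU(B^{K_n})$.

The dihedral group $\langle k_{n+1},l\rangle$ commutes with $K_n$ and intersects it trivially. By Lemma \ref{lem.fixed}, it acts freely on $B^{K_n}$ through $\Ad\pi$. The fixed point algebra of $k_{n+1}$ for this action is $B^{K_{n+1}}$. So Lemma \ref{lem.dihedral} gives $x_i,x_i'\in\cU(B^{K_{n+1}})$ with
\begin{equation}\label{eq.KAK}
\bigl\|\pi_n(s_{n,i})-w_i(\si)\,x_i\;\pi(l)\;x_i'\,w_{i+4}(\si)\;y_i\bigr\|_2<\eps_n.
\end{equation}
By \eqref{eq.outside} and Lemma \ref{lem.fixed}, the formula $w\mapsto\Ad w(\si)$ defines a free action of $\F_4$ on $B^{K_{n+1}}$. Apply Theorem \ref{thm.D} to this action and to the eight targets $w_i(\si)x_iw_i(\si)^*$ and $x_i'$. Multiplying $\si$ by the resulting $1$-cocycle, we get unitaries $\si_i'\in\cU(B^{K_{n+1}})\si_i$ such that, for $i=1,\ldots,4$,
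\begin{equation}\label{eq.steer}
\begin{gathered}
\|\si_i'-\si_i\|_2<\eps_n,\\
\|w_i(\si')-w_i(\si)x_i\|_2<\eps_n,\qquad\|w_{i+4}(\si')-x_i'w_{i+4}(\si)\|_2<\eps_n.
\end{gathered}
\end{equation}
Since $\si_i'$ commutes with $\pi(K_{n+1})$ and $y_i$ commutes with $\pi(K_{n+2})$, there is an admissible $\pi_{n+1}$ with $\pi_{n+1}(s_{n+1,i})=\si_i'$ and $\pi_{n+1}(s_{n+2,i})=y_i$. Now \eqref{eq.step} follows from \eqref{eq.phi}, \eqref{eq.KAK} and \eqref{eq.steer}.

Choose $\pi_1,\pi_2,\ldots$ according to the claim. By the definition of $L_n$,
$$\|\pi_{n+1}(\psi_{n+1}(s))-\pi_n(\psi_n(s))\|_2\leq3\eps_nL_n=3\cdot2^{-n}$$
for each of the generators $s=s_{0,i}$, $s=s_{1,i}$. So the homomorphisms $\pi_n\circ\psi_n:\Gamma_0\to\cU(M)$ converge pointwise in $\|\cdot\|_2$. The limit is a homomorphism that is trivial on every $\ker\psi_n$, and thus factors through $\Gamma$. Since the sets $\cU(B)u_g$ are closed, it is a lift of $\Gamma$.
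\end{proof}

\section{\boldmath Prescribing the values of $1$-cocycles}\label{sec.steer}

Let $F$ be a free group of finite rank. We view $\R[F]\subset\ell^2(F)$, with $F$ acting by left translation. An \emph{additive cocycle} is a map $\gamma:F\to\R[F]$ with $\gamma(gh)=\gamma(g)+g\cdot\gamma(h)$. Its values on a basis of $F$ can be chosen arbitrarily. The following lemma is the flow construction of \cite[Section 3]{OAI26a}, in a form that keeps track of degrees.

\begin{lemma}\label{lem.flow}
Let $(N,\tau)$ be a tracial von Neumann algebra, $\pi:F\to\cU(N)$ a homomorphism and $Z\in\cU(N)$. Assume that the $Z_g=\pi(g)Z\pi(g)^*$, $g\in F$, are free Haar unitaries, and let $P$ be the von Neumann algebra that they generate. For every additive cocycle $\gamma$, there is a homomorphism $\pi':F\to\cU(N)$ such that for all $g\in F$, we have $\pi'(g)\in\cU(P)\pi(g)$ and
$$\|\pi'(g)-\pi(g)\|_2\leq2\|\gamma(g)\|_2,\qquad\|\pi'(g)-Z\pi(g)\|_2\leq2\|\gamma(g)-\delta_e\|_2.$$
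\end{lemma}

\begin{proof}
The conclusion is a statement about a $1$-cocycle for the action $\Ad\pi$ on $P$. We may therefore assume that $N=P\rtimes F$ and $\pi(g)=u_g$. Let $S_g$ be the principal argument of $Z_g$. It is self-adjoint, with $e^{\ii S_g}=Z_g$, $\tau(S_g)=0$ and $\|S_g\|_2<2$. For $\xi\in\R[F]$, put $S(\xi)=\sum_g\xi(g)S_g$. By orthogonality, $\|S(\xi)\|_2\leq2\|\xi\|_2$.

The $S_g$ are free and have infinite spectrum, so they satisfy no polynomial relation. Let $\cP$ be the unital algebra that they generate. Then $\cA=\bigoplus_g\cP u_g$ is the algebraic free product of $\C[S_e]$ and $\C[F]$. Because $\gamma$ is a real additive cocycle, there is a $*$-derivation $\partial:\cA\to\cA$ with
$$\partial(S_e)=0\qquad\text{and}\qquad\partial(u_g)=\ii S(\gamma(g))u_g.$$

We claim that $\tau\circ\partial=0$. Since $\partial$ preserves each $\cP u_g$, it is enough to check this on $\cP$. The functional $\tau\circ\partial$ vanishes on scalars and on commutators. Modulo these, $\cP$ is spanned by the products $y_1\cdots y_n$ where $y_j\in\C[S_{g_j}]$ has trace zero, $g_j\neq g_{j+1}$, and $g_n\neq g_1$ if $n\geq2$. Indeed, when $g_n=g_1$, moving $y_n$ to the front gives a combination of shorter reduced products. We have $\partial(y_j)=\ii[S(\gamma(g_j)),y_j]$, which settles the case $n=1$. For $n\geq2$, it shows that $\tau(\partial(y_1\cdots y_n))$ is a linear combination of terms $\tau(S_hy)$, where $y$ is a cyclic permutation of $y_1\cdots y_n$. These terms vanish, because reduced products of different lengths are orthogonal. The claim is proved.

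Let $s$ run through a basis of $F$. For $U=(U_s)_s$ in the real Banach space $\prod_sPu_s$, denote by $U_g\in Pu_g$ the reduced word $g$ evaluated at $U$, with adjoints in place of inverses. Consider the polynomial differential equation
$$\frac{d}{dt}U_s=\ii\Bigl(\sum_g\gamma(s)(g)\;U_gS_eU_g^*\Bigr)U_s,\qquad U_s(0)=u_s.$$
The sum is a self-adjoint element of $P$. So $U_s^*U_s$ is constant, and $U_s(t)$ is unitary. In particular the solution stays bounded, and exists for all $t\in\R$. It is real analytic, since the vector field is polynomial.

Let $\theta_t:\cA\to N$ be the $*$-homomorphism with $\theta_t(S_e)=S_e$ and $\theta_t(u_s)=U_s(t)$. Then $\frac{d}{dt}\theta_t(y)=\theta_t(\partial y)$ for all $y\in\cA$. By the claim, all derivatives of the analytic function $t\mapsto\tau(\theta_t(y))$ vanish at $0$. So $\theta_t$ preserves $\tau$, and hence $\|\cdot\|_2$. For $\lambda\in\{0,1\}$, we get that
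$$\frac{d}{dt}\bigl(e^{-\ii\lambda tS_e}\,\theta_t(u_g)\bigr)=\ii\,e^{-\ii\lambda tS_e}\,\theta_t\bigl(S(\gamma(g)-\lambda\delta_e)\,u_g\bigr)$$
has $2$-norm at most $2\|\gamma(g)-\lambda\delta_e\|_2$. Integrating over $[0,1]$, we see that $\pi'(g)=\theta_1(u_g)$ has the required properties.
\end{proof}

The next lemma comes from \cite[Section 4]{OAI26a}. We replace the spectral argument given there by an explicit formula.

\begin{lemma}\label{lem.small}
Let $\F_3=\langle a,b,c\rangle$ and $\eta>0$. There exist $w_0\in\F_3$ and an additive cocycle $\gamma$ on $\F_3$ such that $\gamma(b)=\gamma(c)=0$, $\|\gamma(a)\|_2\leq\eta$ and $\|\gamma(w_0)-\delta_e\|_2\leq\eta$.
\end{lemma}

\begin{proof}
Take an integer $n\geq\eta^{-2}$ and put $q=n^2$. The elements $t_j=ab^jcb^{-j}$, $j\geq1$, form a free family. So do the products $p_j=t_1\cdots t_j$, $j\geq1$. Put $p_0=e$ and $w_0=p_{q+1}$. If $\gamma(a)=\xi$ and $\gamma(b)=\gamma(c)=0$, then
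$$\gamma(w_0)=T\xi,\qquad\text{where}\qquad T\xi=\sum_{j=0}^qp_j\cdot\xi.$$
Consider the bipartite graph on $\F_3\times\{0,1\}$ that joins $(g,1)$ to $(p_jg,0)$ for $0\leq j\leq q$. Contracting the edges with $j=0$ gives a disjoint union of Cayley graphs of the free group on $p_1,\ldots,p_q$. So this graph is a $(q+1)$-regular forest, and $T$ is its adjacency operator from side $1$ to side $0$.

Root the component of $(e,0)$ at this vertex and discard one branch at the root, so that each remaining vertex has $q$ children. Let $\zeta_j$ be the indicator function of the $q^j$ vertices of depth $j$, normalized to be a unit vector. Then $\zeta_0=\delta_e$ and $T\zeta_{2j+1}=n(\zeta_{2j}+\zeta_{2j+2})$. Defining
$$\xi=\frac1n\sum_{j=0}^{n-1}(-1)^j\Bigl(1-\frac jn\Bigr)\zeta_{2j+1},\qquad\text{we get}\qquad T\xi=\zeta_0-\frac1n\sum_{j=1}^n(-1)^j\zeta_{2j}.$$
Both $\|\xi\|_2$ and $\|T\xi-\delta_e\|_2$ are at most $n^{-1/2}\leq\eta$.
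\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.D}]
First assume that $m=1$. Write $\F_4=\langle a,b,c,d\rangle$ and put $\eta=\eps/4$. Take $w_0$ and $\gamma$ from Lemma \ref{lem.small}. Choose $\rho\in(0,1)$ with $2-2\rho\leq\eta^2$. Then choose an integer $L\geq1$ such that $r=\rho^L$ satisfies $2r/(1-r)\leq\eta$. We prove that
$$w=w_0\,d^L$$
has the required property. Fix a free action $\al$ of $\F_4$ on $B$ and $z\in\cU(B)$. Put $M=B\rtimes\F_4$, and write $\al$ also for the ultrapower action on $B^\om$.

By Theorem \ref{thm.known}(4), take a Haar unitary $v_0\in B^\om$ that is free from $M$. By (F1), the algebra $B$ and the Haar unitaries $\al_g(v_0)$, $g\in\F_4$, form a free family. Define the unitaries
$$v=(v_0+\rho)(1+\rho v_0)^{-1},\qquad V=v\,\al_d(v)\cdots\al_d^{L-1}(v),\qquad\widetilde V=(V-r)(1-rV)^{-1}.$$
Let $\mathcal I$ be the norm closed linear span of the nonempty positive words in the $\al_g(v_0)$. It is an algebra on which $\tau$ vanishes. We have $v\in\rho+\mathcal I$, hence $V\in r+\mathcal I$, and hence $\widetilde V\in\mathcal I$. It follows that $\widetilde V$ is a Haar unitary, and
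\begin{equation}\label{eq.noise}
\|v-1\|_2=\sqrt{2-2\rho}\leq\eta,\qquad\|\widetilde V-V\|=\|r(V^2-1)(1-rV)^{-1}\|\leq\eta.
\end{equation}

The sets $\{hd^j\mid0\leq j<L\}$, $h\in\F_3$, are pairwise disjoint. So $B$ and the Haar unitaries $\al_h(\widetilde V)$, $h\in\F_3$, form a free family. Put $Z=z\,\al_{w_0}(\widetilde V)^*$. By (F2), the elements
$$\al_h(Z)=\al_h(z)\,\al_{hw_0}(\widetilde V)^*,\qquad h\in\F_3,$$
are free Haar unitaries in $B^\om$. Lemma \ref{lem.flow} now gives a homomorphism $\pi'$ on $\F_3$ with $\pi'(h)\in\cU(B^\om)u_h$ and
$$\|\pi'(s)-u_s\|_2\leq2\eta\quad(s=a,b,c),\qquad\|\pi'(w_0)-Zu_{w_0}\|_2\leq2\eta.$$
Extend $\pi'$ to $\F_4$ by $\pi'(d)=vu_d$. Then $\pi'(w)=\pi'(w_0)Vu_d^L$, while $Zu_{w_0}\widetilde Vu_d^L=zu_w$. By \eqref{eq.noise},
$$\|\pi'(d)-u_d\|_2\leq\eta\qquad\text{and}\qquad\|\pi'(w)-zu_w\|_2\leq3\eta.$$
Represent the four unitaries $\pi'(s)u_s^*$ by sequences in $\cU(B)$. Since $\F_4$ is free, the terms with a given index are the values on the generators of a $1$-cocycle for $\al$. As $3\eta<\eps$, this $1$-cocycle satisfies the required inequalities for a set of indices in $\om$.

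For $m\geq2$, we use induction. Take $w_1,\ldots,w_{m-1}$ for the precision $\eps/2$, and let $\ell\geq1$ bound their lengths. Take $w_m$ as above for the precision $\eps/(2\ell)$. Given $\al$ and $z_1,\ldots,z_m$, first choose a $1$-cocycle $x$ for the targets $z_1,\ldots,z_{m-1}$. Then apply the property of $w_m$ to the free action $g\mapsto\Ad x_g\circ\al_g$ and the target $z_mx_{w_m}^*$. The resulting $1$-cocycle $x'$ satisfies $\|x'_g-1\|_2<\eps/2$ for all $g$ of length at most $\ell$. So $g\mapsto x'_gx_g$ is the required $1$-cocycle for $\al$.
\end{proof}

\section{Locally free groups}\label{sec.locfree}

A finitely generated subgroup $H$ of a free group $F$ is \emph{compressed} if no subgroup between $H$ and $F$ has smaller rank than $H$. Let $s_1,\ldots,s_r$ be a basis of $F$ and $h_1,\ldots,h_m$ a basis of $H$. Define the $m\times r$ matrix $J$ over $\Z[F]$ by $h_i-1=\sum_jJ_{ij}(s_j-1)$. Let $\mathcal D(F)$ be the division closure of $\mathbb Q[F]$ in the algebra of operators affiliated with $L(F)$. It is a division ring by \cite{L93}. By \cite[Corollary 1.2]{JZ24}, a compressed subgroup is \emph{$L^2$-independent}, which means that the rows of $J$ are left linearly independent over $\mathcal D(F)$.

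\begin{lemma}\label{lem.dense}
If $H<F$ is compressed, the tuples $(\gamma(h_1),\ldots,\gamma(h_m))$, where $\gamma$ is an additive cocycle on $F$, are dense in $\ell^2(F,\R)^m$.
\end{lemma}

\begin{proof}
The matrix $J$ has a right inverse over $\mathcal D(F)$. As a matrix over $L(F)$, it therefore has left support $1$. So $J:\ell^2(F)^r\to\ell^2(F)^m$ has dense range. Since $J$ is real and bounded, $J(\R[F]^r)$ is dense in $\ell^2(F,\R)^m$. Finally, $\gamma(h_i)=\sum_jJ_{ij}\cdot\gamma(s_j)$ for every additive cocycle $\gamma$.
\end{proof}

\begin{proposition}\label{prop.extend}
Let $M$ be the crossed product of a II$_1$ factor $B$ by a free cocycle action of a free group $F$ of finite rank. Let $H<F$ be compressed, with basis $h_1,\ldots,h_m$. For every lift $\pi$ of $H$ and every $\eps>0$, there is a lift $\pi'$ of $F$ with $\|\pi'(h_i)-\pi(h_i)\|_2<\eps$ for all $i$.
\end{proposition}

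\begin{proof}
Take $\eta>0$ with $2m\eta<\eps$. By Lemma \ref{lem.dense}, choose additive cocycles $\gamma_1,\ldots,\gamma_m$ with $\|\gamma_i(h_i)-\delta_e\|_2\leq\eta$ and $\|\gamma_i(h_j)\|_2\leq\eta$ for $j\neq i$.

Conjugate any lift of $F$ by a Haar unitary in $B^\om$ that is free from $M$. We get a homomorphism $\pi_0$ with $\pi_0(g)\in\cU(B^\om)u_g$ such that $Q_0=\pi_0(F)''$ is free from $M$. The $\pi(h_i)$ are free Haar unitaries, because every nontrivial reduced word in them has nontrivial degree. So, writing $Q_i=Q_0\vee\{\pi(h_1),\ldots,\pi(h_i)\}''$, the Haar unitary $\pi(h_i)$ is free from $Q_{i-1}$.

We construct homomorphisms $\pi_i:F\to\cU(Q_i)$, $i=1,\ldots,m$, with $\pi_i(g)\in\cU(B^\om)u_g$. Given $\pi_{i-1}$, put
$$Z=\pi(h_i)\,\pi_{i-1}(h_i)^*\in B^\om\cap Q_i.$$
By (F2), $Z$ is a Haar unitary that is free from $Q_{i-1}$. Since $\tau(\pi_{i-1}(g))=0$ for $g\neq e$, it follows from (F1) that the conjugates of $Z$ under $\pi_{i-1}(F)$ are free. They lie in $B^\om\cap Q_i$. Applying Lemma \ref{lem.flow} to $\gamma_i$, we find $\pi_i$ with
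$$\|\pi_i(h_i)-\pi(h_i)\|_2\leq2\eta\qquad\text{and}\qquad\|\pi_i(h_j)-\pi_{i-1}(h_j)\|_2\leq2\eta\quad(j\neq i).$$
In the end, $\|\pi_m(h_i)-\pi(h_i)\|_2\leq2m\eta<\eps$ for all $i$. We obtain $\pi'$ by representing the unitaries $\pi_m(s_j)$ by sequences in $\cU(B)u_{s_j}$ and choosing a suitable index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Let $\Gamma=\{g_1,g_2,\ldots\}$ be locally free. Put $H_0=\{e\}$. Among the finitely generated subgroups of $\Gamma$ that contain $H_{n-1}$ and $g_n$, let $H_n$ be one of minimal rank. Then $H_n$ is compressed in $H_{n+1}$.

Fix a free cocycle action of $\Gamma$ on a II$_1$ factor. By Proposition \ref{prop.extend}, we can successively choose lifts $\pi_n$ of $H_n$ such that $\|\pi_{n+1}(g_j)-\pi_n(g_j)\|_2<2^{-n}$ for all $j\leq n$. Their pointwise limit is a lift of $\Gamma$. So $\Gamma\in\VC$. As recalled in the introduction, this implies by \cite{P18} that $L(\Gamma)$ embeds into $L(\F_2)$.
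\end{proof}

\section{\boldmath A treeable group outside $\VCC$}\label{sec.cartan}

Put $W=a^2baca\in\F_3=\langle a,b,c\rangle$. Since $W$ begins and ends with $a$, no cancellation occurs in reduced words in $W,b,c$. So the group $G$ of Theorem \ref{thm.C} is the increasing union of the subgroups $G_n=\langle a_n,b,c\rangle$, each of which is free of rank $3$.

In this section, groups act on the right and null sets are ignored. For a free pmp action of $G$ on $(Y,\mu)$, we denote the orbit relations of $G$ and $G_n$ by $\cR$ and $\cR_n$. The cost of a Borel graph is half its average degree. A \emph{treeing} of an equivalence relation is an acyclic Borel graph whose components are the equivalence classes. By \cite[Th\'eor\`eme IV.1]{G99}, all treeings of a pmp equivalence relation have the same cost. In particular, every treeing of $\cR_n$ has cost $3$.

The following lemma is contained in the usual proof that treeability passes to subrelations, see \cite[Th\'eor\`eme 5]{G99} and \cite[Proposition 3.3]{JKL01}.

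\begin{lemma}\label{lem.induced}
If $\cT$ is a treeing of a countable Borel equivalence relation and $\cS$ is a Borel subrelation, then $\cS$ has a treeing that contains $\cT\cap\cS$.
\end{lemma}

\begin{proof}
Enumerate the $\cT$-neighbors of each point in a Borel way. Let $C$ be an $\cS$-class. In the tree that contains $C$, send each vertex outside $C$ to its first neighbor that is closer to $C$. Iterating gives a retraction onto $C$ whose fibers are subtrees. Contracting these fibers produces a tree on $C$ that contains all edges of $\cT$ between points of $C$. The construction is Borel.
\end{proof}

\subsection{A treeable action}

The next proof uses an approximate form of the measure free factors of \cite{G05}.

\begin{proposition}\label{prop.treeable}
The group $G$ has a free ergodic pmp action with a treeing of cost $3$.
\end{proposition}

\begin{proof}
Let $G$ act by translation on the $3$-adic integers $\Z_3$, through the homomorphism $a_n\mapsto4^{-n}$, $b\mapsto0$, $c\mapsto0$. Its product $Y=\Z_3\times[0,1]^G$ with the Bernoulli action is free and ergodic. We claim that for every treeing $\cT$ of $\cR_n$ and every $\eps>0$, there is a treeing $\cT'$ of $\cR_{n+1}$ with $\cost(\cT\setminus\cT')<\eps$.

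Write $a=a_{n+1}$, so that $a_n=W$. Fix $k\geq2$. For $0\leq j<3^k$, let $Y_j$ be the set of points whose first coordinate $y_0$ satisfies $4^{n+1}y_0\equiv j$ modulo $3^k$. The sets $Y_j$ are invariant under $b$ and $c$, and are cyclically permuted by $a$. Start with the treeing of $\cR_{n+1}$ given by $a,b,c$. Successively for $j=0,1,\ldots,3^k-4$, replace the edges $\{y,ya\}$, $y\in Y_j$, by the edges $\{y,yW\}$, $y\in Y_j$. At step $j$, the path from $ya$ to $yW$ labeled by $abaca$ only uses $a$-edges that start in $Y_{j+1}\cup Y_{j+2}\cup Y_{j+3}$. These are still present. So each new edge joins the same two components of the remaining forest as the edge that it replaces, and we again have a treeing.

Let $E_k$ be the union of the last three sets $Y_j$. Let $\cS_k\subset\cR_n$ be generated by $b$, $c$ and the restriction of $W$ to $Y\setminus E_k$. We have found a treeing of $\cR_{n+1}$ that contains a treeing of $\cS_k$. Replacing the latter by any other treeing of $\cS_k$ again gives a treeing of $\cR_{n+1}$. By Lemma \ref{lem.induced}, we thus find a treeing $\cT'$ of $\cR_{n+1}$ containing $\cT\cap\cS_k$. The sets $E_k$ decrease to a null set, so the $\cS_k$ increase to $\cR_n$. As $\cT$ has finite cost, the claim follows by taking $k$ large.

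Using the claim, choose treeings $\cT_n$ of $\cR_n$ with $\cost(\cT_n\setminus\cT_{n+1})\leq2^{-n}$. By taking this cost small enough, we can also ensure the following: for all $y$ outside a set of measure $2^{-n}$, the $\cT_n$-paths from $y$ to $yb,yc,ya_0,\ldots,ya_n$ lie in $\cT_{n+1}$. Indeed, outside a set of measure $2^{-n-1}$ these paths stay in $y\mathcal F$ for a fixed finite set $\mathcal F\subset G$, and the endpoints of the removed edges form a set of measure at most $2\cost(\cT_n\setminus\cT_{n+1})$.

The graph $\bigcup_n\bigcap_{m\geq n}\cT_m$ is acyclic and has cost $3$. By the Borel--Cantelli lemma, it generates $\cR$.
\end{proof}

\subsection{Almost invariant sets from folding}

\begin{lemma}\label{lem.fold}
Let $\F_3=\langle a,b,c\rangle$ act freely and pmp on $(Y,\mu)$. Assume that the orbit relation is generated by $W,b,c$ together with a Borel graph of cost less than $\eps$. For every Borel set $Y_0\subset Y$, there is a Borel set $U\subset Y$ with
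$$\mu(U\cap Y_0)=\tfrac12\mu(Y_0)\qquad\text{and}\qquad\mu(Ug\mathbin\triangle U)\leq60\,\eps\quad\text{for } g=b,c.$$
\end{lemma}

\begin{proof}
Write the extra graph as a union of partial maps $y\mapsto yg_j$, $y\in X_j$, with $g_j\neq e$ and $\sum_j\mu(X_j)<\eps$. We may assume that there are finitely many of them. To see this, keep the first $n$ maps and add the restriction of $a$ to the set of $y$ that are not yet connected to $ya$. The measure of this set tends to zero as $n\to\infty$.

\emph{A labeled graph.} We define a Borel graph $\Theta$ with oriented edges labeled by $a,b,c$. It has a \emph{base vertex} $\overline y$ for each $y\in Y$. For each $y\in Y$ and $g\in\{W,b,c\}$, and for each $y\in X_j$ and $g=g_j$, attach a new path from $\overline y$ to $\overline{yg}$ that spells the reduced word $g$. Each vertex lies over a point of $Y$ in the obvious way. Each edge lies over a pair $(y,s)$ with $s\in\{a,b,c\}$, and goes from a vertex over $y$ to a vertex over $ys$. These fibers have bounded size, and we number the edges in each fiber in a Borel way.

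We consider quotients of $\Theta$ in which identifications take place only within fibers. In such a quotient, let $v(y)$ be the number of vertices over $y$ and $e(y)$ the number of edges starting at these vertices. For $\Theta$ itself, $\int(e-v)\,d\mu=2+\sum_j\mu(X_j)$. So
\begin{equation}\label{eq.euler}
\int_Y(e-v)\,d\mu<2+\eps.
\end{equation}

\emph{Folding.} Given a quotient, a triple $(s,i,j)$ and a Borel set $E\subset Y$, we \emph{fold over $E$} as follows. Let $E'$ be the set of $y\in E$ such that the $i$-th and $j$-th edges of $\Theta$ over $(y,s)$ exist, are distinct in the quotient, and there have the same origin or the same terminus. For each $y\in E'$, identify these two edges and also their other endpoints. Then $\int e\,d\mu$ drops by $\mu(E')$, while $\int v\,d\mu$ drops by at most $\mu(E')$. So \eqref{eq.euler} is preserved.

Choose a sequence of triples, indexed by $n\geq0$, in which each triple occurs infinitely often. Choose increasing Borel sets $(E_t)_{0\leq t\leq1}$ with $E_0=\emptyset$, $E_1=Y$ and $\mu(E_t)=t$. Put $\Theta_0=\Theta$, and obtain $\Theta_{n+t}$ from $\Theta_n$ by folding over $E_t$ with the $n$-th triple. The identifications increase with time. In their union $\Theta_\infty$, two edges with the same label and the same origin or terminus are equal.

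Denote the successive vertices of the $W$-path starting at $\overline y$ by $\overline y,v_1(y),\ldots,v_5(y),\overline{yW}$, and put
$$U_t=\{y\in Y\mid v_1(y)=\overline{ya}\ \text{ in }\Theta_t\}.$$
These sets increase and $U_0=\emptyset$. A fold over $E$ only changes the vertices over $E\cup Es$, so that $\mu(U_{t'}\setminus U_t)\leq2(t'-t)$ for $t\leq t'$. By assumption, $\overline y$ and $\overline{ya}$ are connected in $\Theta$. So they are joined in $\Theta_\infty$ by a path without backtracking. Its label is a reduced word, which equals $a$ because the action is free. This single edge must be the first edge of the $W$-path. So the $U_t$ exhaust $Y$. By continuity, we can fix $t$ such that $U=U_t$ satisfies $\mu(U\cap Y_0)=\mu(Y_0)/2$.

\emph{Almost invariance.} We work in $\Theta_t$. Each edge at a vertex leaves it in one of the six directions $a^{\pm1},b^{\pm1},c^{\pm1}$. All six directions occur at a base vertex, and at least two occur at any other vertex. So the integer $f(y)=\sum_{p\text{ over }y}(\deg p-2)$ is at least $4$. Call $y$ \emph{good} if $f(y)=4$. Then $\overline y$ has exactly one edge in each direction, and all other vertices over $y$ have degree $2$. By invariance of $\mu$ and \eqref{eq.euler},
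$$\int_Yf\,d\mu=2\int_Y(e-v)\,d\mu<4+2\eps.$$
So the points that are not good have measure less than $2\eps$.

Let $y\in U$ be such that $ya$, $ya^2$, $ya^2b$, $ya^2ba$ and $ya^2bac$ are good. We follow the $W$-path from $\overline y$.
\begin{itemize}
\item Since $v_1(y)=\overline{ya}$, we get $v_2(y)=v_1(ya)$. The directions $a^{-1},a,b$ occur at this vertex, so it is a base vertex. Hence $ya\in U$.
\item It follows that $v_3(y)=\overline{ya^2b}$, and then $v_4(y)=v_1(ya^2b)$. The directions $a^{-1},a,c$ occur at this vertex, so it is a base vertex. Hence $ya^2b\in U$.
\item It follows that $v_5(y)=\overline{ya^2bac}$, and then $v_1(ya^2bac)=\overline{yW}$. Hence $ya^2bac\in U$.
\end{itemize}
So for $g\in\{a,a^2b,a^2bac\}$, we have $\mu(Ug\setminus U)\leq10\eps$ and thus $\mu(Ug\mathbin\triangle U)\leq20\eps$. Each of $b$ and $c$ is a product of three of these elements or their inverses.
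\end{proof}

Recall that a pmp action is \emph{strongly ergodic} if every sequence of asymptotically invariant sets $U_n$ satisfies $\mu(U_n)(1-\mu(U_n))\to0$.

\begin{proposition}\label{prop.nowhere}
Let $G$ act freely and pmp on $(Y,\mu)$, with treeable orbit relation. If $Y_0\subset Y$ has positive measure and is invariant under $\langle b,c\rangle$, then the action of $\langle b,c\rangle$ on $Y_0$ is not strongly ergodic.
\end{proposition}

\begin{proof}
Let $\cT$ be a treeing of $\cR$. Both $\cT$ and the treeing of Proposition \ref{prop.treeable} pull back to treeings of the product action. So $\cost(\cT)=3$, and therefore $\cost(\cT\cap\cR_n)\to3$. By Lemma \ref{lem.induced}, the relation $\cR_{n+1}$ has a treeing that contains $\cT\cap\cR_n$, and this treeing has cost $3$. So $\cR_{n+1}$ is generated by $\cR_n$ and a graph whose cost tends to zero as $n\to\infty$. Applying Lemma \ref{lem.fold} to $G_{n+1}$, we get sets $U_n$ that are asymptotically invariant under $b$ and $c$ and satisfy $\mu(U_n\cap Y_0)=\mu(Y_0)/2$.
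\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
By Proposition \ref{prop.treeable}, $G$ is treeable. By \cite{H06}, an ergodic treeable pmp equivalence relation of cost $3$ is the orbit relation of a free action of $\F_3$. So $G$ is orbit equivalent to $\F_3$. By Theorem \ref{thm.B}, $G\in\VC$.

It remains to show that $G\notin\VCC$. As in \cite[Proposition 6.3]{PSV18}, we use a Connes--Jones cocycle. Take a surjection $\kappa:\F_\infty\to G$ with infinite kernel $N$, and a set theoretic section $g\mapsto\widetilde g$ with $\widetilde e=e$. Let $\cS$ be the orbit relation of the Bernoulli action of $\F_\infty$ on $Y=[0,1]^{\F_\infty}$. Then $A=L^\infty(Y)$ is a Cartan subalgebra of the II$_1$ factor $B=A\rtimes N$. The unitaries $u_{\widetilde g}\in A\rtimes\F_\infty$ implement a cocycle action of $G$ on $A\subset B$. Its $2$-cocycle takes values in $\cN_B(A)$, and it is outer on the orbit relation of $N$.

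Assume that $G\in\VCC$. Then there are $w_g\in\cN_B(A)$ such that $g\mapsto w_gu_{\widetilde g}$ is a homomorphism. These unitaries normalize $A$, and define a pmp action $*$ of $G$ on $Y$ with $y*g\in y\,\kappa^{-1}(g)$. This action is free. Its orbit relation is contained in $\cS$, and is therefore treeable.

By \cite[Theorem 1]{CI08}, every subrelation of a Bernoulli orbit relation admits a countable partition of $Y$ into invariant sets, such that the subrelation is hyperfinite on one of these sets and strongly ergodic on each of the others. Apply this to the orbit relation of $\langle b,c\rangle$ for the action $*$. The hyperfinite piece is null, because $\langle b,c\rangle\cong\F_2$ acts freely and preserves the measure. So $\langle b,c\rangle$ acts strongly ergodically on an invariant set of positive measure. This contradicts Proposition \ref{prop.nowhere}.
\end{proof}

\end{document}
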